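\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\JUMP}[1]{[\![#1]\!]}
\newcommand{\bV}{\mathbf V}
\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bq}{\mathbf q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
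\newcommand{\cF}{\mathcal F}
\newcommand{\sv}{\mathsf v}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sfc}{\mathsf c}
\newcommand{\cRay}{c_{\mathrm R}}
\newcommand{\ddt}{\tfrac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{From Adhesive Contact to Griffith's Criterion\\ in Three-Dimensional Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a crack growing along a plane in a three-dimensional, possibly anisotropic, elastic body with inertia and without viscosity. The crack energy accounts for toughness and line tension. For all finite-energy data and globally in time, solutions of an adhesive contact system converge in the brittle limit, along subsequences, to evolutions satisfying a weak form of Griffith's dynamic criterion. This is an inequality for the configurational momentum, with errors controlled by the deficit in the energy balance. Neither the speed nor the topology of the crack is restricted. The deficit vanishes as long as the front is smooth and slower than Rayleigh waves. The main result is a weak-strong uniqueness principle: every such evolution coincides with a classical solution of Griffith's problem, in any mixture of fracture modes, for as long as the latter exists. In particular, classical solutions are unique, and they are the strong limits of the adhesive solutions. The proof uses a relative energy adapted to the square-root singularity and a cancellation between the frequencies $\xi$ and $2\xi$ in the inertial terms.
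\end{abstract}

\section{Introduction}

The variational theory of quasistatic crack growth initiated in \cite{FM} now rests on general existence theorems, cf.\ e.g.\ \cite{DT,FL}. In \emph{dynamic} fracture the governing law has long been known \cite{Freund}. The displacement solves the equations of elastodynamics off the crack, and the normal speed $\sv$ of the front is tied to the dynamic energy release rate $G$ and to the toughness $G_{\mathrm c}$ by \emph{Griffith's criterion}
\begin{equation}\label{griffith-intro}
\sv\ge0,\qquad G\le G_{\mathrm c},\qquad (G_{\mathrm c}-G)\,\sv=0 .
\end{equation}
Its analysis is much less developed. The quantity $G$ is read off from the singularity of a regular solution, so that \eqref{griffith-intro} has no evident meaning at the level of finite energy. The energy balance does have one, but a crack at rest always satisfies it.

For a \emph{prescribed} crack, existence of the displacement is proved in \cite{DL,Tasso}, and the energy release rate of a smoothly moving antiplane crack is computed in \cite{NS,CLT}. For the \emph{coupled} problem in two dimensions, \textsc{Dal Maso}, \textsc{Larsen} and \textsc{Toader} \cite{DLT16,DLT19} construct evolutions which satisfy a weak maximal dissipation condition within a class of cracks obeying a priori regularity bounds. Existence and uniqueness under \eqref{griffith-intro} are known for the debonding of a film in one dimension \cite{DLN} and with radial symmetry \cite{LMS}; see \cite{LMRS} for a formulation in higher dimension. In these debonding models the unknown is scalar and there is no square-root singularity.

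The starting point of this paper is the work of \textsc{Rossi} and \textsc{Thomas} \cite{RT}. They let an unknown crack evolve on a flat interface in any dimension, and obtain brittle evolutions as limits of adhesive contact, as done in \cite{RSZ} in the rate-independent case. Their material is of Kelvin--Voigt type. In their limit the bulk and the surface energies obey \emph{separate} balances, so that no mechanical energy flows into the crack. This is the viscoelastic paradox, cf.\ \cite{CS}. Moreover, as they point out in \cite[Sec.\ 2.3]{RT}, the limiting flow rule contains no term through which the stresses drive the crack.

Here we remove the viscosity and show that the adhesive-to-brittle limit then produces Griffith's criterion, for the full system of three-dimensional elastodynamics.

\subsection*{The adhesive contact system}

The body $\Omega\subset\R^3$ contains a flat interface $\Gamma$, and the crack is a compact set $K(t)\subset\overline\Gamma$ which grows with $t$. The displacement solves
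\[
\varrho\ddot u-\dv\sigma(u)=f\quad\text{in }\Omega\setminus\Gamma,\qquad
\sigma(u)e_3=k\,\mathbf 1_{\Gamma\setminus K(t)}\JUMP u\quad\text{on both sides of }\Gamma,
\]
where $\JUMP u$ is the jump across $\Gamma$ and $k$ is the stiffness of the adhesive. As in \cite{Rou,RT}, the crack is governed by \emph{semistability}: at fixed displacement, no enlargement of $K(t)$ lowers the sum of the adhesive energy and the crack energy.

The crack energy in \cite{RT} has the form $a|K|+bP(K)$, with $P$ the perimeter. We use the variant
\begin{equation}\label{crack-energy}
\cG(K):=a\,|K^r|,\qquad r:=b/a,
\end{equation}
where $K^r$ is the planar $r$-neighborhood of $K$. Energies of neighborhoods are familiar from eigenfracture \cite{SFO,DF}. By Steiner's formula, $\cG(K)$ equals $a|K|+bP(K)$ plus a multiple of the Euler characteristic whenever $K$ is a smooth set of reach at least $r$. Both energies therefore lead to the same law for the front, namely \eqref{griffith-intro} with
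\[
G_{\mathrm c}=a+b\kappa,\qquad \kappa\text{ the curvature of the front.}
\]
The advantage of \eqref{crack-energy} is that a new, isolated crack costs a fixed amount of energy, however small it is. The line tension $b>0$ is arbitrary.

\subsection*{The brittle limit: difficulties and results}

The first difficulty is that
\begin{itemize}
\item[(1)] semistability loses its driving term as $k\to\infty$, and without viscosity the energies are not known to converge.
\end{itemize}
We show that semistability implies an inequality for Eshelby's configurational momentum (Theorem \ref{thm:adh}). This inequality survives the limit, up to errors bounded by the deficit in the energy balance. We call the resulting objects \emph{Griffith evolutions}, and \textbf{Theorem \ref{thm:limit}} gives their global existence. Configurational forces go back to \cite{Esh}, and they were cast into variational inequalities for cracks in \cite{SL}. Bounding all defects by the defect of the energy is a device from fluid mechanics \cite{FGSW}.

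Such a notion is useful only if it determines the motion. This is the content of the \textbf{main result, Theorem \ref{thm:main}}. The energy balance is exact as long as the front is smooth and sub-Rayleigh, regular Griffith evolutions satisfy \eqref{griffith-intro}, and \emph{every Griffith evolution coincides with a classical solution as long as the latter exists}. The competing evolution is not assumed to be continuous in time or subsonic. We know of no earlier global solution concept for dynamic fracture in three dimensions with this property.

We use the relative energy method \cite{Daf,BDS}. In its versions for moving interfaces \cite{Jer,FH}, one works in a frame attached to the smooth interface and exploits the coercivity of the perimeter, and we do the same. Two further difficulties are specific to cracks.
\begin{itemize}
\item[(2)] The velocity of the classical solution is not an admissible test function for the weak one, since it jumps on a different set.
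\item[(3)] Two square-root singularities at distance $h$ differ by an energy of order $|h|$, whereas the relative energy is of order $h^2$. Hence the error terms cannot be estimated one by one.
\end{itemize}
We resolve (2) by a corrector which is linear in the difference of the two solutions and moves the singularity of the test function to the weak front. The static errors in (3) then cancel because of Griffith's criterion and of its time derivative. The inertial errors do not cancel. We prove that they are time derivatives of lower order quantities, in the spirit of normal forms \cite{Sha}, by comparing the phases of the solution at the frequencies $\xi$ and $2\xi$ (Lemma \ref{l:null}).

\paragraph{Plan of the paper.}
Section \ref{s:2} contains the solution concepts, the statements, and a discussion of their scope. The adhesive system is analyzed in Section \ref{s:3}, and the limit $k\to\infty$ is taken in Section \ref{s:4}. Theorem \ref{thm:main} is proved in Section \ref{s:5}.

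\section{Setup, solution concepts, and main results}\label{s:2}

\begin{notation}\upshape
Let $\Pi:=\{x_3=0\}$. For $E\subset\Pi$ we denote by $|E|$ the area and by $P(E)$ the perimeter, and set $E^\rho:=\{x\in\Pi:\dist(x,E)<\rho\}$. Interiors, boundaries and open discs $B_\rho(p)$ are relative to $\Pi$. The \emph{reach} of a compact set $E$ is the supremum of the $\rho$ such that every point of $E^\rho$ has a unique nearest point in $E$. Compact sets converge with respect to the Hausdorff distance $d_{\mathrm H}$. We write $\partial_Wu:=\nabla u\,W$ and $[\varphi]_s^t:=\varphi(t)-\varphi(s)$. Gradients of displacements are taken off $\Pi$. Positive constants $c,C$ may change between occurrences.
\end{notation}

\paragraph{Basic assumptions.}
The sets $\Omega\subset\R^3$ and $\Omega\cap\{\pm x_3>0\}$ are bounded Lipschitz domains, and $\Gamma:=\Omega\cap\Pi$ is convex. The Dirichlet boundary $\Gamma_{\mathrm D}\subset\partial\Omega$ is relatively open and may be empty. The numbers $\varrho,a,b$ are positive, and $r=b/a$. The stress is $\sigma(u)=\mathbb C\nabla u$, where the constant tensor $\mathbb C$ has the major and minor symmetries and is positive definite on symmetric matrices.

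\paragraph{Function spaces.}
Let $\bH:=L^2(\Omega;\R^3)$, and let $(\cdot,\cdot)$ and $\|\cdot\|$ be the $L^2(\Omega)$ product and norm. Set
\begin{align*}
\bV&:=\{v\in H^1(\Omega\setminus\Gamma;\R^3):v=0\text{ on }\Gamma_{\mathrm D}\},\qquad
\bV(K):=\{v\in\bV:\JUMP v=0\text{ a.e.\ on }\Gamma\setminus K\},\\
\bZ&:=\{\zeta\in L^2(0,T;\bV)\cap H^1(0,T;\bH):\zeta=0\text{ near }t=0\text{ and }t=T\}.
\end{align*}
Let $\cW$ be the set of smooth fields $W:[0,T]\times\Omega\to\R^3$ with $W_3=0$ which vanish for $x$ outside a compact subset of $\Omega$.

The \emph{Rayleigh speed} $\cRay$ is the largest number such that
\[
\cRay^2\int\varrho|\partial_ev|^2\dd x\le\int\sigma(v):\nabla v\dd x
\quad\text{for all }v\in H^1(\R^3\setminus\Pi;\R^3)\text{ and all unit }e\in\Pi .
\]
It is positive by Korn's inequality, and for isotropic materials it is the usual speed of surface waves. Freezing $W$ by a fine partition of unity $\sum\varphi_i^2=1$ and using Korn's inequality, one obtains for $W\in\cW$ and every $\lambda>\|W\|_\infty/\cRay$
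\begin{equation}\label{garding}
\varrho\|\partial_{W(t)}v\|^2\le\lambda^2(\sigma(v),\nabla v)+C_{W,\lambda}\|v\|^2\qquad\text{for all }v\in\bV,\ t\in[0,T].
\end{equation}

\paragraph{Cracks, data, and energies.}
Let $\cK$ be the class of nonempty compact sets $K\subset\overline\Gamma$ such that
\begin{equation}\label{class}
\text{for every }x\in\Pi\setminus K\text{ there is }p\in\Pi\text{ with }|x-p|\le r\le\dist(p,K).
\end{equation}
This is only a normalization, since every compact set can be enlarged to an element of $\cK$ without changing the energy \eqref{crack-energy}, cf.\ Lemma \ref{l:class}. We fix data
\[
K_0\in\cK,\qquad u_0\in\bV(K_0),\qquad u_1\in\bH,\qquad f\in L^2(0,T;\bH).
\]
A pair $(u,K)$ is \emph{admissible} if $K:[0,T]\to\cK$ is nondecreasing,
\[
u\in \mathrm C^0_{\mathrm{weak}}([0,T];\bV)\cap W^{1,\infty}(0,T;\bH),\qquad \dot u\in \mathrm C^0_{\mathrm{weak}}([0,T];\bH),
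\]
and $(u,\dot u,K)(0)=(u_0,u_1,K_0)$. Its bulk energy and its \emph{energy deficit} are
\begin{equation}\label{deficit}
\cQ(u):=\tfrac\varrho2\|\dot u\|^2+\tfrac12(\sigma(u),\nabla u),\qquad
D(t):=\int_0^t(f,\dot u)\dd s-\big[\cQ(u)+\cG(K)\big]_0^t .
\end{equation}
Thus $D=0$ is Griffith's energy balance. For $W\in\cW$ the configurational momentum and its source are
\begin{align*}
\cP_W(u)&:=(\varrho\dot u,\partial_Wu),\\
\cS_W(u)&:=\int_\Omega\Big(\varrho\dot u\cdot\partial_{\dot W}u+\tfrac12\big(\sigma(u){:}\nabla u-\varrho|\dot u|^2\big)\dv W-\sigma(u){:}(\nabla u\nabla W)+f\cdot\partial_Wu\Big)\dd x .
\end{align*}
If $\Phi_\eps$ is the flow of $W(t,\cdot)$ at frozen time $t$, the cost of advancing the crack along $W$ is
\begin{equation}\label{Psi}
\Psi(K;W):=\limsup_{\cK\ni K'\to K,\ \eps\downarrow0}\frac{\cG(K'\cup\Phi_\eps(K'))-\cG(K')}{\eps},
\end{equation}
where $K'=K$ is allowed. By construction $\Psi$ is nonnegative, upper semicontinuous in $K$, and positively homogeneous in $W$. As $\cG$ is Lipschitz (Lemma \ref{l:class}), $\Psi$ is Lipschitz in $W$ for the supremum norm, uniformly in $K$.

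\subsection{Semistable energetic solutions of the undamped adhesive system}

The following is the solution concept of \cite{Rou,RT}, without viscosity.

\begin{definition}\label{d:adh}
An admissible pair $(u,K)$ is a \emph{semistable energetic solution} with stiffness $k>0$ if
\begin{equation}\label{mom-k}
\int_0^T\big((\varrho\dot u,\dot\zeta)-(\sigma(u),\nabla\zeta)+(f,\zeta)\big)\dd t=\int_0^T\!\!\int_{\Gamma\setminus K(t)}k\JUMP u\cdot\JUMP\zeta\dd x\dd t\quad\text{for all }\zeta\in\bZ,
\end{equation}
and if, for all $t\in[0,T]$ and all compact sets $\widetilde K$ with $K(t)\subset\widetilde K\subset\overline\Gamma$,
\begin{equation}\label{semistab}
\int_{\widetilde K\setminus K(t)}\tfrac k2|\JUMP{u(t)}|^2\dd x\le\cG(\widetilde K)-\cG(K(t)),\qquad
\int_{\Gamma\setminus K(t)}\tfrac k2|\JUMP{u(t)}|^2\dd x\le D(t).
\end{equation}
\end{definition}

The two conditions in \eqref{semistab} are semistability and the energy inequality.

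\begin{theorem}[Existence and configurational inequality for fixed $k$]\label{thm:adh}
For every $k>0$ there is a semistable energetic solution. Every such solution satisfies, for each $W\in\cW$ and all $s<t$ outside a null set,
\begin{equation}\label{conf-k}
\big[\cP_W(u)\big]_s^t\le\int_s^t\Big(\cS_W(u)+\Psi(K;W)+\int_{\Gamma\setminus K}\tfrac k2|\JUMP u|^2\dv W\dd x\Big)\dd\tau .
\end{equation}
\end{theorem}

\subsection{Griffith evolutions and classical solutions of the brittle system}

\begin{definition}[Griffith evolution]\label{d:weak}
An admissible pair $(u,K)$ is a \emph{Griffith evolution} if it satisfies
\begin{itemize}
\item[-] the brittle constraint $u(t)\in\bV(K(t))$ for all $t$, and the momentum balance
\begin{equation}\label{mom}
\int_0^T\big((\varrho\dot u,\dot\zeta)-(\sigma(u),\nabla\zeta)+(f,\zeta)\big)\dd t=0
\end{equation}
for all $\zeta\in\bZ$ with $\zeta(t)\in\bV(K(t))$ for a.a.\ $t$;
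\item[-] the energy inequality $D(t)\ge0$ for all $t$;
\item[-] the configurational inequality: there is a constant $c_*$ such that, for each $W\in\cW$ and all $s<t$ outside a null set,
\begin{equation}\label{conf}
\big[\cP_W(u)\big]_s^t\le\int_s^t\big(\cS_W(u)+\Psi(K;W)+c_*\|\nabla_{t,x}W\|_\infty D\big)\dd\tau+\frac{\|W\|_\infty}{\cRay}\big(D(s)+D(t)\big).
\end{equation}
\end{itemize}
\end{definition}

We turn to classical solutions on an interval $[0,T_*]$, with $0<T_*\le T$. We say that $K$ is a \emph{smooth sub-Rayleigh crack} on $[0,T_*]$ if
\begin{itemize}
\item[-] each $K(t)\subset\Gamma$ is the closure of a smooth open set and has reach larger than $r$;
\item[-] the signed distance $d(t,\cdot)$ from the front $\gamma(t):=\partial K(t)$, negative in $K(t)$, is smooth in $(t,x)$ near the front;
\item[-] the normal speed $\sv:=-\partial_td$ satisfies $0\le\sv<\cRay$.
\end{itemize}
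We put $\nu:=\nabla d$ and, on the front, $\kappa:=\dv\nu$. Then $\kappa>-1/r$, that is, $a+b\kappa>0$. Both $\sv$ and $\nu$ are constant along the normals, and we extend $d,\sv,\nu$ independently of $x_3$. Fix a smooth $\chi:\R\to[0,1]$ with small support and $\chi=1$ near $0$, and set
\begin{equation}\label{Wbar}
\overline W:=\chi(d)\chi(x_3)\,\sv\,\nu,\qquad \partial_tX_t=\overline W(t,X_t),\quad X_0=\mathrm{id}.
\end{equation}
We extend $\overline W$ to an element of $\cW$ with $\|\overline W\|_\infty<\cRay$. The map $X_t$ preserves $x_3$, carries $K_0$ onto $K(t)$, and satisfies $d(t,X_t)=d(0,\cdot)$ near $\gamma:=\gamma(0)$. Near $\gamma$ we use the coordinates
\[
x=y+z_1\nu(0,y)+z_2e_3,\qquad y\in\gamma,\quad z=(z_1,z_2)\in Q,
\]
with $Q$ a small square centered at the origin. We write $\partial_y$ for the arclength derivative and $\partial_1,\partial_2$ for the derivatives in $z_1,z_2$.

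\begin{definition}[Regular pairs and classical solutions]\label{d:classical}
An admissible pair $(u,K)$ on $[0,T_*]$ is \emph{regular} if $K$ is a smooth sub-Rayleigh crack, \eqref{mom} holds on $(0,T_*)$, and $v:=u\circ X$, $F:=(f\circ X)\det\nabla X$ have the following properties.
\begin{itemize}
\item[{\rm(R1)}] $v\in \mathrm C^3([0,T_*];\bV(K_0))$, $F\in \mathrm C^1([0,T_*];\bH)$, and $|F|+|\dot F|\le C|z|^{-1/2}$ on $\gamma\times Q$.
\item[{\rm(R2)}] On $\gamma\times Q$ one has $v=U+v^{\mathrm{reg}}$. Here $|z|^{-1/2}U$ is a smooth function of $t$, $y$ and the polar angle $\arg z\in[-\pi,\pi]$, and $v^{\mathrm{reg}}\in \mathrm C^3\big([0,T_*]\times\gamma;H^2(Q\setminus\{z_2=0\})\big)$.
\item[{\rm(R3)}] $\JUMP v=\sqrt{(-z_1)^+}\,\bq(t,y,z_1)$ and $\JUMP U=\sqrt{(-z_1)^+}\,\bq(t,y,0)$ near $\gamma$, with $\bq$ smooth.
\end{itemize}
Its \emph{energy release rate} at the point $X_t(y)$ of the front is
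\begin{equation}\label{G}
G:=\int_{\R^2}\Big(\sigma(U)\nabla\eta\cdot\partial_1U-\tfrac12\big(\sigma(U){:}\nabla U+\varrho\sv^2|\partial_1U|^2\big)\partial_1\eta\Big)\dd z ,
\end{equation}
where $\eta\in \mathrm C_c^\infty(\R^2)$ equals $1$ near $0$, and the $z$-axes are identified with $\nu(t,X_t(y))$ and $e_3$. A regular pair is a \emph{classical solution} if
\begin{equation}\label{griffith}
G\le a+b\kappa,\qquad(a+b\kappa-G)\,\sv=0\qquad\text{on }\gamma(t),\ t\in[0,T_*].
\end{equation}
\end{definition}

Formula \eqref{G} is the domain form of the usual energy flux integral \cite[Ch.\ 5]{Freund}. Lemma \ref{l:regular} shows that it does not depend on $\eta$. Conditions (R2) and (R3) express the standard square-root structure at a crack front; compare \cite{NS,CLT} for moving tips and \cite{CDD} for static fronts in three dimensions.

\subsection{Main results}

\begin{theorem}[Adhesive-to-brittle limit and global existence]\label{thm:limit}
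Let $(u_k,K_k)$ be semistable energetic solutions with $k\to\infty$, and let $D_k$ be their deficits. There are a subsequence and a Griffith evolution $(u,K)$ on $[0,T]$ such that, for every $t\in[0,T]$,
\begin{gather}
u_k(t)\rightharpoonup u(t)\text{ in }\bV,\qquad\dot u_k(t)\rightharpoonup\dot u(t)\text{ in }\bH,\qquad K_k(t)\to K(t),\label{convs}\\
\cQ(u_k-u)(t)+D_k(t)\to D(t).\label{defect}
\end{gather}
In particular, a Griffith evolution exists for all data.
\end{theorem}

\begin{theorem}[Griffith's criterion and weak-strong uniqueness]\label{thm:main}
Let $(u,K)$ be any Griffith evolution.
\begin{enumerate}
\item {\bf Energy balance:} if $K$ is a smooth sub-Rayleigh crack on $[0,T_*]$, then $D=0$ a.e.\ in $(0,T_*)$.
\item {\bf Griffith's criterion:} if $(u,K)$ is regular on $[0,T_*]$, then it is a classical solution.
\item {\bf Weak-strong uniqueness:} if $(\bar u,\bar K)$ is a classical solution on $[0,T_*]$ with the same data, then $u(t)=\bar u(t)$ and $K(t)=\bar K(t)$ for all $t\in[0,T_*]$.
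\item {\bf Strong convergence:} in the situation of Item 3, every family $(u_k,K_k)$ of semistable energetic solutions satisfies, for all $t\in[0,T_*]$ and as $k\to\infty$,
\[
u_k(t)\to\bar u(t)\text{ in }\bV,\quad\dot u_k(t)\to\dot{\bar u}(t)\text{ in }\bH,\quad K_k(t)\to\bar K(t),\quad\int_{\Gamma\setminus K_k(t)}\!\!k|\JUMP{u_k(t)}|^2\dd x\to0 .
\]
\end{enumerate}
\end{theorem}

\subsubsection*{Discussion of the results}

{\bf Propagation criterion:} By Item 2, a regular crack cannot stay at rest once $G$ exceeds $a+b\kappa$. Thus \eqref{conf} plays the role of the maximal dissipation condition of \cite{DLT16,DLT19}, but it needs no class of smooth competitors. By Theorem \ref{thm:limit} and Item 3, classical solutions are themselves Griffith evolutions, and they are unique. Their fronts may be partly at rest and partly in motion.

\noindent{\bf Energy balance:} Item 1 assumes nothing on $u$ beyond finite energy. For a classical solution the bulk supplies the power $\int_{\gamma(t)}G\,\sv$ to the crack, and this is positive whenever the front moves. This is the exchange of energy which is absent in \cite{RT}.

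\noindent{\bf What is not proved:} We do not show that $D$ vanishes, or that the evolution is unique, after the front has become singular or has reached the Rayleigh speed. We do not prove local existence of classical solutions for general smooth data, so Items 3 and 4 are conditional, as is usual for weak-strong principles. The proof uses $b>0$ and the form \eqref{crack-energy} of the crack energy. As in \cite{RT}, the crack is confined to a plane and interpenetration is not excluded.

The next example shows that, for isotropic materials, every smooth sub-Rayleigh crack occurs in a classical solution.

\begin{example}\upshape
Let the material be isotropic with shear modulus $\mu_0$, and let $K$ be a smooth sub-Rayleigh crack with unit tangent $\tau$. On the front put $\omega_0:=(1-\varrho\sv^2/\mu_0)^{1/2}$ and define $q_0>0$ by $\frac\pi4\mu_0\omega_0q_0^2=a+b\kappa$. Extend $\tau,\omega_0,q_0$ constantly along the normals, and set
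\[
u:=\chi(x_3)\Big(\chi(d)\,q_0\,\tau\,\im\sqrt{d+i\omega_0x_3}+\mathbf c\;x_3\im\sqrt{d+ix_3}\Big).
\]
The first term is the mode III field. Its traction on the crack faces is $\pm\sqrt{-d}$ times a smooth vector, and a smooth $\mathbf c(t,x_1,x_2)$ can be chosen so that the second term cancels it. In $f:=\varrho\ddot u-\dv\sigma(u)$ the terms of order $|z|^{-3/2}$ cancel, and (R1)--(R3) hold. Formula \eqref{G} gives $G=\frac\pi4\mu_0\omega_0q_0^2=a+b\kappa$. Hence $(u,K)$ is a classical solution for this load and its own initial values.
\end{example}

\section{Analysis of the adhesive system ($k$ fixed)}\label{s:3}

We begin with three lemmas which are also used later. The concavity in the first one goes back to \cite{Kne}.

\begin{lemma}[The class $\cK$]\label{l:class}
Let $E\subset\overline\Gamma$ be compact and nonempty.
\begin{enumerate}
\item The function $s\mapsto|E^{\sqrt s}|$ is concave on $(0,\infty)$, and $\cG$ is Lipschitz with respect to $d_{\mathrm H}$.
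\item There is $\widehat E\in\cK$ with $E\subset\widehat E$ and $\cG(\widehat E)=\cG(E)$.
\item If $K\in\cK$, then $\partial K$ has finite length. The functions whose jump is supported in a compact subset of $\operatorname{int}K$ are dense in $\bV(K)$.
\item The class $\cK$ is compact. If $K_n\to K$ in $\cK$, then each compact subset of $\operatorname{int}K$ lies in $K_n$ for large $n$, and $\mathbf 1_{K_n}\to\mathbf 1_K$ a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Ad 1.:} For finite $E$, split $E^\rho$ by the Voronoi cells of the points of $E$. The derivative of $|E^\rho|$ with respect to $\rho^2$ is half the total angle of the arcs $\partial B_\rho(x)$, $x\in E$, lying in the respective cells. It is nonincreasing, because the cells are convex. The general case follows by monotone approximation. Concavity gives $|E^{r+\eps}|\le(1+\eps/r)^2|E^r|$, whence the Lipschitz bound.

{\bf Ad 2.:} Take $\widehat E:=\Pi\setminus\bigcup\{B_r(p):\dist(p,E)\ge r\}$. Then $\widehat E^r=E^r$, and $\widehat E\subset\overline\Gamma$ by convexity.

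{\bf Ad 3.:} Passing to the limit in \eqref{class}, we find for each $x\in\partial K$ a unit vector $\nu_x$ with $B_r(x+r\nu_x)\cap K=\emptyset$, that is,
\begin{equation}\label{disc}
(x'-x)\cdot\nu_x\le\tfrac1{2r}|x'-x|^2\qquad\text{for all }x'\in K .
\end{equation}
Let $x,x'\in\partial K$ with $|x-x'|\le r/2$, and let $\nu_x,\nu_{x'}$ lie within $1/4$ of a unit vector $e$. Then $|(x-x')\cdot e|\le\frac12|x-x'|$. Hence finitely many Lipschitz graphs cover $\partial K$.

A set of finite length has zero capacity in $\R^3$ \cite[Sec.\ 4.7]{EG}. So there are functions $0\le\eta_n\le1$, equal to $1$ near $\partial K$, with $\eta_n\to0$ in $H^1(\R^3)$. For bounded $v\in\bV(K)$ we have $(1-\eta_n)v\to v$ in $\bV$. Bounded functions are dense in $\bV(K)$ by truncation of the components.

{\bf Ad 4.:} Condition \eqref{class} is closed, since distance functions converge uniformly. If $x_n\notin K_n$ and $x_n\to x$, the same argument yields $p$ with $|x-p|\le r\le\dist(p,K)$, so that $x\notin\operatorname{int}K$. Finally, $|\partial K|=0$ by Item 3.
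\end{proof}

\begin{lemma}[Compactness]\label{l:compact}
Let $(u_n,K_n)$ be admissible pairs with deficits $D_n\ge0$, solving $\varrho\ddot u_n-\dv\sigma(u_n)=f$ in distributions on $(0,T)\times(\Omega\setminus\Gamma)$. Then $\|u_n\|_\bV$, $\|\dot u_n\|$ and $D_n$ are uniformly bounded. A subsequence converges to an admissible pair as in \eqref{convs}, and $\JUMP{u_n}\to\JUMP u$ in $\mathrm C^0([0,T];L^2(\Gamma))$.
\end{lemma}

\begin{proof}
The bounds follow from \eqref{deficit} by the inequalities of Gronwall and Korn. The equation bounds $\ddot u_n$ in $L^2(0,T;H^{-1}(\Omega\setminus\Gamma))$. By the Arzel\`a--Ascoli theorem, along a subsequence $u_n$ converges uniformly in $H^{3/4}(\Omega\setminus\Gamma)$ and $\dot u_n$ uniformly in $H^{-1}(\Omega\setminus\Gamma)$. By Helly's theorem for increasing families of compact sets \cite[Sec.\ 6]{DT}, a further subsequence of $K_n$ converges at every time.
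\end{proof}

The third lemma allows us to test with a derivative of a finite-energy solution.

\begin{lemma}[Inner variations]\label{l:inner}
Let $O\subset\R^n$ be open and bounded, and let $\mathfrak a(v,w)=\int_O\mathbb B\,\mathrm Dv:\mathrm Dw$ be a symmetric form with coefficients smooth on $\overline O$. Let $Y$ be a smooth field whose flow $\Phi_\eps$ preserves $O$. For $v\in H^1(O)$ put $\Delta_\eps v:=(v\circ\Phi_\eps-v\circ\Phi_{-\eps})/(2\eps)$. Then $\Delta_\eps v\to\partial_Yv$ in $L^2(O)$ and $\mathfrak a(v,\Delta_\eps v)\to-\frac12\mathfrak a'_Y(v,v)$, where $\mathfrak a'_Y$ is the symmetric form given by
\begin{equation}\label{aprime}
\tfrac12\mathfrak a_Y'(v,v):=\int_O\Big(\tfrac12(\partial_Y\mathbb B+\mathbb B\dv Y)\mathrm Dv:\mathrm Dv-\mathbb B\,\mathrm Dv:(\mathrm Dv\,\mathrm DY)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first convergence is standard. Let $\mathfrak a_\eps(v,w):=\mathfrak a(v\circ\Phi_{-\eps},w\circ\Phi_{-\eps})$. By a change of variables, the coefficients of $(\mathfrak a_\eps-\mathfrak a)/\eps$ converge uniformly to those of $\mathfrak a'_Y$. By symmetry, $2\eps\,\mathfrak a(v,\Delta_\eps v)=(\mathfrak a-\mathfrak a_\eps)(v,v\circ\Phi_\eps)$, and $v\circ\Phi_\eps\to v$ in $H^1(O)$.
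\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:adh}}

{\bf Existence:} We use an alternating scheme. Let $\tau=T/N$, $t_j=j\tau$ and $K^0=K_0$. On $[t_j,t_{j+1}]$ we solve the linear hyperbolic equation \eqref{mom-k} with the crack frozen at $K^j$, starting from the state reached at $t_j$. Its solution $u_\tau$ satisfies the energy identity \cite[Ch.\ 3, Sec.\ 8]{LM}. Then we choose $K^{j+1}$ as a minimizer of
\[
K\mapsto\cG(K)+\int_{\Gamma\setminus K}\tfrac k2|\JUMP{u_\tau(t_{j+1})}|^2\dd x\qquad\text{among all }K\in\cK\text{ with }K\supset K^j .
\]
A minimizer exists by Lemma \ref{l:class}. By Item 2 of that lemma it is minimal among all compact sets between $K^j$ and $\overline\Gamma$.

Put $K_\tau:=K^j$ on $[t_j,t_{j+1})$. The pair $(u_\tau,K_\tau)$ satisfies \eqref{mom-k}, the energy inequality at all times, and semistability at the times $t_j$. For $j=0$ the latter holds because $u_0\in\bV(K_0)$. We let $\tau\to0$ by means of Lemma \ref{l:compact}. Equation \eqref{mom-k} and the energy inequality pass to the limit by Lemma \ref{l:class} and lower semicontinuity. So does semistability, if we use the competitors $\widetilde K\cup K_\tau(t)$.

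\noindent{\bf Inequality \eqref{conf-k}:} First let $W$ vanish near $t=0$ and $t=T$. We apply Lemma \ref{l:inner} on $(0,T)\times(\Omega\setminus\Gamma)$ with $Y=(0,W)$, and test \eqref{mom-k} with $\Delta_\eps u$. The left-hand side tends to $\int_0^T\cS_W(u)\dd t$.

At a fixed time write $j:=\JUMP u$, $j_\eps:=j\circ\Phi_\eps$ and $\mathsf z:=\mathbf 1_{\Gamma\setminus K}$. After a change of variables, the right-hand side is $-\int_0^TI_\eps\dd t$ with
\[
I_\eps=\frac k{2\eps}\int_\Gamma(\mathsf z\circ\Phi_\eps)(\det\nabla\Phi_\eps-1)\,j\cdot j_\eps\dd x+\frac k{2\eps}\int_\Gamma(\mathsf z\circ\Phi_\eps-\mathsf z)\,j\cdot j_\eps\dd x .
\]
The first term tends to $\int_{\Gamma\setminus K}\frac k2|j|^2\dv W$. In the second, $\mathsf z\circ\Phi_\eps-\mathsf z$ equals $1$ on $K\setminus\Phi_{-\eps}(K)$, equals $-1$ on $\Phi_{-\eps}(K)\setminus K$, and vanishes elsewhere. On these two sets we use, for $\iota\in(0,1)$, respectively
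\[
j\cdot j_\eps\le(1+\iota)|j_\eps|^2+\tfrac1{4\iota}|j_\eps-j|^2,\qquad -j\cdot j_\eps\le\tfrac14|j_\eps-j|^2 .
\]
We change variables once more and apply semistability with $\widetilde K=K\cup\Phi_\eps(K)$. This bounds the second term by
\[
(1+\iota)(1+C\eps)\frac{\cG(K\cup\Phi_\eps(K))-\cG(K)}\eps+\frac k{8\iota}\,\frac{\|j_\eps-j\|^2_{L^2(\Gamma)}}\eps .
\]
By interpolation between $L^2$ and $H^1$, the last quotient is at most $C\|j\|^2_{H^{1/2}(\Gamma)}$. It tends to zero for smooth $j$, hence for all $j\in H^{1/2}(\Gamma)$. In particular $I_\eps$ is uniformly bounded from above. Fatou's lemma and $\iota\downarrow0$ give
\[
\int_0^T\Big(\cS_W(u)+\Psi(K;W)+\int_{\Gamma\setminus K}\tfrac k2|j|^2\dv W\dd x\Big)\dd t\ge0 .
\]
For general $W$, apply this to $\theta W$ with $0\le\theta\in \mathrm C_c^\infty(0,T)$. Since $\cS_{\theta W}=\theta\cS_W+\dot\theta\,\cP_W$, we obtain \eqref{conf-k} at the Lebesgue points of $\cP_W(u)$. \hfill$\square$

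\section{Passage from adhesive to brittle: Proof of Theorem \ref{thm:limit}}\label{s:4}

{\bf Convergences and brittle constraint:} Lemma \ref{l:compact} gives \eqref{convs}. By weak convergence, $\cQ(u_k)-\cQ(u)-\cQ(u_k-u)\to0$ at every time. The work of $f$ and the crack energies converge. This proves \eqref{defect}, and hence $D\ge0$. From $\int_{\Gamma\setminus K_k(t)}|\JUMP{u_k(t)}|^2\le C/k$ and Lemma \ref{l:class} we infer $u(t)\in\bV(K(t))$.

\noindent{\bf Momentum balance:} Let $\zeta=\theta(t)v$, where $\theta$ is Lipschitz with support in $(s,T)$ and $\JUMP v$ is supported in a compact subset of $\operatorname{int}K(s)$. For large $k$ this set lies in $K_k(t)$ for all $t\ge s$. The right-hand side of \eqref{mom-k} then vanishes, and \eqref{mom} follows for $\zeta$. By Lemma \ref{l:class} it extends to all $v\in\bV(K(s))$.

For a general test function, mollify in time with a kernel supported in $(\tau,2\tau)$. The result is smooth in time and takes values in $\bV(K(t-\tau))$. Its piecewise affine interpolants on grids finer than $\tau$ are finite sums of functions of the above type. These approximations converge in $L^2(0,T;\bV)\cap H^1(0,T;\bH)$, which proves \eqref{mom}.

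\noindent{\bf Configurational inequality:} In $\cP_W(u_k)-\cP_W(u)$ and $\cS_W(u_k)-\cS_W(u)$, the terms linear in $u_k-u$ tend to zero at every time. For the quadratic terms we use $\|u_k-u\|\to0$, together with \eqref{garding} and Korn's inequality. By \eqref{defect} and \eqref{semistab}, at every time,
\begin{align*}
\limsup_{k\to\infty}|\cP_W(u_k)-\cP_W(u)|&\le\frac{\|W\|_\infty}{\cRay}D,\\
\limsup_{k\to\infty}\Big(\cS_W(u_k)+\int_{\Gamma\setminus K_k}\tfrac k2|\JUMP{u_k}|^2\dv W\dd x\Big)&\le\cS_W(u)+c_*\|\nabla_{t,x}W\|_\infty D,
\end{align*}
where $c_*$ depends only on $\Omega,\varrho,\mathbb C$. Moreover $\limsup_k\Psi(K_k;W)\le\Psi(K;W)$. The integrands in \eqref{conf-k} are bounded by $C(1+\|f\|)$, so Fatou's lemma gives \eqref{conf}. \hfill$\square$

\section{Griffith's criterion and weak-strong uniqueness: Proof of Theorem \ref{thm:main}}\label{s:5}

The proof is organized as follows.
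\begin{itemize}
\item[-] In Section \ref{ss:fine} we show that a crack close to a smooth one is a Lipschitz graph, and we estimate $\cG$ and $\Psi$ there.
\item[-] In Section \ref{ss:frame} we pass to the frame of a smooth front and prove Items 1 and 2.
\item[-] In Section \ref{ss:local} we reduce Item 3 to short times and define the distance between the two solutions.
\item[-] In Section \ref{ss:corr} we construct the corrector and derive the relative energy inequality.
\item[-] Its static and inertial terms are estimated in Sections \ref{ss:static} and \ref{ss:inertial}. Items 3 and 4 follow in Section \ref{ss:end}.
\end{itemize}

\subsection{Fine properties of cracks close to a smooth one}\label{ss:fine}

We use two results of Federer \cite[Thms.\ 4.19, 5.6, 5.19]{Fed}. First, if $E\subset\Pi$ is the closure of a bounded Lipschitz open set with reach at least $\rho$, then
\begin{equation}\label{steiner}
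|E^\rho|=|E|+\rho P(E)+\pi\rho^2\,\mathrm{Eu}(E),
\end{equation}
with $\mathrm{Eu}$ the Euler characteristic. Second, a diffeomorphism which is $\eps$-close to the identity in $\mathrm C^2$ maps a set of reach at least $r$ to a set of reach at least $r-C\eps$.

\begin{lemma}\label{l:graph}
Let $\bar K\subset\Gamma$ be the closure of a smooth open set with reach larger than $r$. Let $d$ be its signed distance and $\pi$ the projection onto $\partial\bar K$.
\begin{enumerate}
\item If $K\supset\bar K$ is compact and $\cG(K)\le\cG(\bar K)$, then $K=\bar K$.
\end{enumerate}
If $K\in\cK$ and $d_{\mathrm H}(K,\bar K)$ is small enough, then:
\begin{enumerate}
\setcounter{enumi}{1}
\item $K=\{d\le h\circ\pi\}$ near $\partial\bar K$ and $K=\bar K$ elsewhere, where $\|h\|_{W^{1,\infty}(\partial\bar K)}\to0$ as $d_{\mathrm H}(K,\bar K)\to0$;
\item $\cG(K)=a|K|+bP(K)+\pi ar^2\,\mathrm{Eu}(\bar K)$;
\item if $W\cdot\nabla d\ge\frac12|W|$ in a neighborhood of $\partial K$, then
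\[
\Psi(K;W)\le\tfrac{\mathrm d}{\mathrm d\eps}\big(a|\Phi_\eps(K)|+bP(\Phi_\eps(K))\big)\big|_{\eps=0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r_1>r$ below the reach. For $y\in\partial\bar K$, the disc $B_{r_1}(y+r_1\nabla d(y))$ misses $\bar K$.

{\bf Ad 1.:} Let $x\in K\setminus\bar K$. Moving from $x$ along the normal if necessary, we find $p$ with $|p-x|<r<d(p)$. A neighborhood of $p$ then lies in $K^r\setminus\bar K^r$, so $\cG(K)>\cG(\bar K)$.

{\bf Ad 2.:} Let $\iota:=d_{\mathrm H}(K,\bar K)$; below, $o(1)$ refers to $\iota\to0$. If $x$ and $p$ are as in \eqref{class}, then $d(p)\ge r-\iota$ and $d(x)\ge-\iota$. Thus $\{d<-\iota\}\subset K\subset\{d\le\iota\}$.

For $x\in\partial K$ we have $|d(x)|\le\iota$ and $d(x+r\nu_x)\ge r-\iota$. By compactness this forces $\nu_x=\nabla d(x)+o(1)$, uniformly in $x$. Using \eqref{disc} at both $x,x'\in\partial K$, we obtain
\[
|d(x)-d(x')|\le o(1)|x-x'|+C|x-x'|^2 .
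\]
So each normal segment meets $\partial K$ exactly once, and the resulting function $h$ has Lipschitz constant $o(1)$.

{\bf Ad 3.:} By \eqref{steiner} it suffices to show that $K$ has reach at least $r$. Let $0<\dist(p,K)<r$, let $x$ be a nearest point, and put $n:=(p-x)/|p-x|$. We claim that $B_r(x+rn)$ misses $K$. This implies that $x$ is the only nearest point.

Approach $x$ along $\partial K$ from either side, by sequences $x_j$ for which $(x_j-x)/|x_j-x|\to\tau_\pm$ and $\nu_{x_j}\to\nu_\pm$. The discs $B_r(x+r\nu_\pm)$ miss $K$, so $\nu_\pm\cdot\tau_\pm\le0$. Inequality \eqref{disc} at $x_j$ gives the opposite sign. Hence $\nu_\pm\perp\tau_\pm$. As $x$ is a nearest point, $n\cdot\tau_\pm\le0$ and $n\cdot\nabla d(x)\ge0$. Thus $n$ lies on the short arc between $\nu_-$ and $\nu_+$.

A point $x+se$ of $B_r(x+rn)$, with $|e|=1$, which lies outside the two discs satisfies $2r\,e\cdot\nu_\pm\le s<2r\,e\cdot n$. Then $e$ lies on the same arc, and the point equals $x+2r\nabla d(x)+o(1)$. Since $r_1>r$, it stays at a fixed positive distance from $\bar K$, so it is not in $K$. The claim follows.

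{\bf Ad 4.:} Let $K'\in\cK$ be close to $K$ and $\eps$ be small. By Item 2 the field $W$ points out of $K'$, so $K'\cup\Phi_\eps(K')=\Phi_\eps(K')=:E$. This set has reach at least $r':=r-C\eps$, so \eqref{steiner} holds for $\rho\le r'$. The concave function $s\mapsto|E^{\sqrt s}|$ lies below its left tangent at $s=(r')^2$. Therefore
\[
\cG(E)\le a|E|+bP(E)+\pi ar^2\,\mathrm{Eu}(\bar K)+C\eps^2 .
\]
By Item 3, the quotient in \eqref{Psi} is at most $a\int_{K'}\dv W+b\int_{\partial K'}\tau\cdot\nabla W\tau+C\eps$, with $\tau$ the unit tangent. Item 3 and Lemma \ref{l:class} also give $P(K')\to P(K)$ as $K'\to K$. By Reshetnyak's continuity theorem \cite[Thm.\ 2.39]{AFP}, the two integrals converge to those for $K$.
\end{proof}

\subsection{The comoving frame and the proof of Items 1 and 2}\label{ss:frame}

Fix a smooth sub-Rayleigh crack, with $\overline W$ and $X$ as in \eqref{Wbar}. Define
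\begin{gather*}
m:=\varrho\det\nabla X,\qquad\beta:=(\nabla X)^{-1}(\overline W\circ X),\qquad Bv:=-m\,\partial_\beta v,\\
A(v,\zeta):=\big(\sigma(v\circ X^{-1}),\nabla(\zeta\circ X^{-1})\big)-(m\,\partial_\beta v,\partial_\beta\zeta).
\end{gather*}
The form $A$ is symmetric and has smooth coefficients. Since $\beta$ has compact support and $\beta_3=0$, the adjoint $B^*$ is a first-order operator, without boundary terms. A dot on $m,B,A$ denotes the time derivative of the coefficients. By \eqref{garding} and Korn's inequality,
\begin{equation}\label{Acoerc}
A(w,w)\ge c\|w\|_\bV^2-C\|w\|^2\qquad\text{for all }w\in\bV .
\end{equation}

Let $(u,K)$ be any admissible pair satisfying \eqref{mom}. Put $v:=u\circ X$, $F:=(f\circ X)\det\nabla X$, and $p:=m\dot v+Bv=m\,\dot u\circ X$. A change of variables turns \eqref{mom} into
\begin{equation}\label{mom-X}
\ddt(p,\zeta)=(p,\dot\zeta)+(\dot v,B\zeta)-A(v,\zeta)+(F,\zeta).
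\end{equation}
This holds on any time interval, for all $\zeta$ of class $L^2(\bV)\cap H^1(\bH)$ with $\zeta(t)\in\bV(X_t^{-1}K(t))$. The function $(p,\zeta)$ is continuous up to the endpoints. Furthermore,
\begin{equation}\label{ES}
\begin{aligned}
\cQ(u)+\cP_{\overline W}(u)&=\sE(v), &\sE(v)&:=\tfrac12(m\dot v,\dot v)+\tfrac12A(v,v),\\
\cS_{\overline W}(u)+(f,\dot u)&=\sS(v)+(F,\dot v),\quad &\sS(v)&:=-\tfrac12(\dot m\dot v,\dot v)-(\dot v,\dot Bv)+\tfrac12\dot A(v,v).
\end{aligned}
\end{equation}
The first identity follows from $\dot v=(\dot u+\partial_{\overline W}u)\circ X$. For the second, write
\[
\tfrac\varrho2\|\dot u\|^2-\tfrac12(\sigma(u),\nabla u)=\tfrac12(m\dot v,\dot v)+(\dot v,Bv)-\tfrac12A(v,v),
\]
and differentiate the coefficients at fixed $(\dot v,\nabla v)$. Here one uses that the Jacobian matrix $\mathsf J$ of $(t,x)\mapsto(t,X_t(x))$ satisfies $\dot{\mathsf J}=\mathrm D(1,\overline W)\,\mathsf J$.

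\begin{lemma}[Energy inequality in the comoving frame]\label{l:restart}
Let $(u,K)$ be a Griffith evolution with $D(t_0)=0$ for some $t_0<T_*$. Then $\cG(K(t))$, and $(u(t),\dot u(t))$ in the norm of $\bV\times\bH$, are right-continuous at $t_0$. With $\lambda:=\|\overline W\|_\infty/\cRay<1$, for a.a.\ $t\in(t_0,T_*)$,
\begin{equation}\label{en-X}
\big[\sE(v)+\cG(K)\big]_{t_0}^t+(1-\lambda)D(t)\le\int_{t_0}^t\big(\sS(v)+(F,\dot v)+\Psi(K;\overline W)+CD\big)\dd s .
\end{equation}
\end{lemma}

\begin{proof}
We have $D(s)+[\cQ(u)]_{t_0}^s+[\cG(K)]_{t_0}^s=\int_{t_0}^s(f,\dot u)\to0$ as $s\downarrow t_0$. Each of the three terms has a nonnegative lower limit, so each tends to zero. This gives the right-continuity, and allows us to take $s=t_0$ in \eqref{conf}. Adding \eqref{deficit} and using \eqref{ES}, we obtain \eqref{en-X}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Item 1]
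Use the frame of $K$ itself, so that $v(t)\in\bV(K_0)$ for all $t$. We apply Lemma \ref{l:inner} to the space-time form in \eqref{mom-X}, with $Y=(\theta(t),0)$ and $\theta\in \mathrm C_c^\infty(0,T_*)$. The functions $\Delta_\eps v$ are admissible, and we obtain
\begin{equation}\label{en-id}
\ddt\sE(v)=\sS(v)+(F,\dot v)
\end{equation}
in distributions. By Lemma \ref{l:restart}, $\sE(v)$ is continuous at $0$, so \eqref{en-id} holds in integrated form on $(0,t)$ for a.a.\ $t$. By Lemma \ref{l:graph}, $\Psi(K;\overline W)\le\ddt\cG(K)$. Hence \eqref{en-X} reduces to $(1-\lambda)D(t)\le C\int_0^tD\dd s$, and $D=0$ a.e.
\end{proof}

\begin{lemma}[Identities for regular pairs]\label{l:regular}
Let $(u,K)$ be regular, and use its own frame. Put $g:=F-\dot p+B^*\dot v$ and $\widehat G(t,y):=G(t,X_t(y))\,|\partial_yX_t(y)|$.
\begin{enumerate}
\item $A(v,\zeta)=(g,\zeta)$ for all $\zeta\in\bV(K_0)$. On each section $\{y\}\times Q$, both $g$ and $\dot g$ are sums of a function bounded by $C|z|^{-1/2}$ and a function bounded in $L^6(Q)$, uniformly in $(t,y)$.
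\item For $W\in\cW$, and for Lipschitz fields $Y$ with compact support in $\Omega$ and $Y_3=0$,
\begin{align}
\ddt\cP_W(u)-\cS_W(u)&=\int_{\gamma(t)}G\,W\cdot\nu\dd\mathcal H^1,\label{G-dyn}\\
\tfrac12A'_Y(v,v)+(g,\partial_Yv)&=-\int_\gamma\widehat G\;Y\cdot\nu(0,\cdot)\dd y .\label{G-stat}
\end{align}
\item $\dot D=\int_{\gamma(t)}(G-a-b\kappa)\,\sv\dd\mathcal H^1$.
\item If $\widehat G(t,y)\ne0$, then $\bq(t,y,0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Ad 1.:} This follows from \eqref{mom-X}, (R1), (R2), and the embedding $H^1\subset L^6$ on half-squares.

{\bf Ad 2.:} If $W$ vanishes near the front, its flow preserves $K(t)$. Then the left-hand side of \eqref{G-dyn} vanishes, by Lemma \ref{l:inner} and \eqref{mom}. So we may replace $W$ by $\eta_\eps W$, where $\eta_\eps:=\eta(d/\eps,x_3/\eps)$.

As $\eps\to0$, all terms tend to zero in distributions in time, except those in which $\eta_\eps$ is differentiated. In these we have $\partial_t\eta_\eps=-\sv\,\partial_\nu\eta_\eps$. Moreover, up to remainders bounded in $L^6$ on each section,
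\[
\nabla u=\partial_1U\otimes\nu+\partial_2U\otimes e_3,\qquad\dot u=-\sv\,\partial_1U .
\]
The remainders contribute $O(\eps^{1/6})$. By homogeneity, $\cS_{\eta_\eps W}(u)\to-\int_{\gamma(t)}G\,W\cdot\nu$, which proves \eqref{G-dyn}.

For smooth $Y$, Item 1 and Lemma \ref{l:inner} allow us in the same way to replace $Y$ by $\eta(z/\eps)Y$ in \eqref{G-stat}. The change of variables $X_t$ turns the surviving terms of \eqref{aprime} into those just computed, with $W=(\nabla X_t\,Y)\circ X_t^{-1}$. On the front $(W\cdot\nu)\circ X_t=Y\cdot\nu(0,\cdot)$, and \eqref{G-stat} follows. Lipschitz fields are reached by mollification.

{\bf Ad 3.:} Testing \eqref{mom-X} with $\dot v$ gives \eqref{en-id}. We subtract \eqref{G-dyn} with $W=\overline W$, and use $\ddt\cG(K)=\int_{\gamma(t)}(a+b\kappa)\sv$.

{\bf Ad 4.:} Test the equation in Item 1 with $\eps^{-1/2}\varphi_1(y)\varphi_2(z/\eps)$, where $\varphi_1$ is smooth and $\varphi_2\in \mathrm C_c^\infty(\R^2;\R^3)$, and let $\eps\to0$. If $\bq(t,y,0)=0$, we find that $U(t,y,\cdot)\in H^1_{\mathrm{loc}}(\R^2)$ solves the system with frozen coefficients in the whole plane. This system is strongly elliptic by \eqref{Acoerc}. Hence $U(t,y,\cdot)$ is smooth, and being homogeneous of degree $1/2$ it vanishes.
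\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Item 2]
By Item 1 and continuity, $D=0$ on $[0,T_*]$. Take $W=\varphi\,\chi(d)\chi(x_3)\nu$ with $\varphi\ge0$ in \eqref{conf}. By \eqref{G-dyn} and Lemma \ref{l:graph} we get $G\le a+b\kappa$. Lemma \ref{l:regular}, Item 3, then gives the second relation in \eqref{griffith}.
\end{proof}

\subsection{Reduction to short times and the distance between the solutions}\label{ss:local}

From now on $(u,K)$ is a Griffith evolution, with deficit $D$, and $(\bar u,\bar K)$ is a classical solution. The objects $X,U,\bq,G,g$ refer to the latter, whose deficit vanishes by Lemma \ref{l:regular}. We set
\[
v:=u\circ X,\qquad\bar v:=\bar u\circ X,\qquad\delta:=v-\bar v .
\]

Let $t_0$ be the supremum of the times $t\le T_*$ such that the two pairs agree on $[0,t]$. By weak continuity, displacements and velocities agree at $t_0$. Moreover $K(t_0)\supset\bar K(t_0)$ and $0\le D(t_0)=\cG(\bar K(t_0))-\cG(K(t_0))$. By Lemma \ref{l:graph}, Item 1, we have $K(t_0)=\bar K(t_0)$ and $D(t_0)=0$.

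\emph{We assume $t_0<T_*$ and show that the pairs agree slightly beyond $t_0$.} We work on an interval $[t_0,t_1]$, which will be shortened finitely many times. No constant grows when $t_1$ decreases.

\paragraph{The weak front as a graph.}
By Lemma \ref{l:restart} and Lemma \ref{l:graph}, Item 1, we have $\bigcap_{t>t_0}K(t)=\bar K(t_0)$. So $K(t)\to\bar K(t_0)$ as $t\downarrow t_0$, and Lemma \ref{l:graph} applies to $K(t)$ and $\overline W(t)$. Pulling back by $X_t$, we find that $X_t^{-1}K(t)$ is the set $K_h$ bounded by a graph $z_1=h(t,y)$ over $\gamma$, where
\begin{equation}\label{hsmall}
\|h(t,\cdot)\|_{W^{1,\infty}(\gamma)}\to0\qquad\text{as }t\downarrow t_0 .
\end{equation}
We write $h':=\partial_yh$. No time derivative of $h$ will be taken.

\paragraph{The part of the front at rest.}
Extend $a+b\kappa-G$ constantly along the normals and multiply it by $\chi(d)$. This defines a smooth function $\mu\ge0$ on $[0,T_*]\times\Pi$, and $\mu\overline W=0$ by \eqref{griffith}.

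Where $\mu(t_0,X_{t_0}(y))=0$ we have $G>0$, hence $\bq(t_0,y,0)\ne0$. Choose $\vartheta\in \mathrm C^\infty(\gamma;[0,1])$ which equals $1$ near this set and is supported where $\bq(t_0,y,0)\ne0$. Put $\gamma_{\mathrm p}:=\{\vartheta<1\}$. For $t\in[t_0,t_1]$ we have $\mu\ge c$, and thus $\overline W=0$, near $X_{t_0}(\overline{\gamma_{\mathrm p}})$. Since $K(t)\supset K(t_0)$, it follows that $h\ge0$ on $\gamma_{\mathrm p}$. With $\mathsf t(x):=\inf\{s:x\in K(s)\}$, Fubini's theorem gives
\begin{equation}\label{pinned}
\Big[\int_K\mu\dd x\Big]_{t_0}^t-\int_{t_0}^t\!\int_{K}\partial_t\mu\dd x\dd s=\int_{K(t)\setminus K(t_0)}\mu(\mathsf t(x),x)\dd x\ge c\int_{\gamma_{\mathrm p}}h(t,y)\dd y .
\end{equation}

\paragraph{The distance.}
Fix a smooth function $\eta_1:\R^2\to[0,1]$, supported in the unit disc and equal to $1$ for $|z|\le1/2$. From now on $\eta(z):=\eta_1(z/\ell)$, with $\ell$ so small that $\bq\neq0$ for $t\in[t_0,t_1]$, $y\in\supp\vartheta$, $|z_1|\le\ell$. The number $\ell$ is fixed in Lemma \ref{l:static}. Constants may depend on it unless we say otherwise.

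At each time define
\[
Y:=h(t,y)\eta(z)\nu(0,y),\qquad\Theta:=\mathrm{id}+Y,\qquad w:=v\circ\Theta-\bar v .
\]
By \eqref{hsmall}, $\Theta$ is bi-Lipschitz and maps $K_0$ onto $K_h$. Hence $w\in\bV(K_0)$. We measure the distance between the solutions by the bounded function
\begin{equation}\label{X}
\cX(t):=\|\dot\delta\|^2+\|w\|_\bV^2+\|h\|^2_{H^1(\gamma)}+\int_{\gamma_{\mathrm p}}h\dd y+D .
\end{equation}

\paragraph{Cross-sections.}
For fixed $(t,y)$ we regard $\psi:=\eta\delta$ as a function of $z\in\R^2$. Let $|\cdot|_2$ and $(\cdot,\cdot)_2$ be the norm and product of $L^2(\R^2)$, and let $\langle z\rangle:=\min\{|z|,1\}$. Put $U^h(z):=U(z_1-h,z_2)$. By $\dot U^h$ we mean the same translate of $\dot U=\partial_tU$. We have $|\nabla_z(U^h-U)|\le C|h||z|^{-3/2}$ for $|z|\ge2|h|$, and $|\nabla_zU|\le C|z|^{-1/2}$. Hence
\begin{equation}\label{Uh}
|\nabla_z(U^h-U)|_2^2\le C|h|,\qquad|\langle z\rangle\nabla_z(U^h-U)|_2^2\le Ch^2 .
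\end{equation}
The same holds for any profile with the homogeneity and smoothness in (R2). Define
\[
e(t,y):=|\nabla_z(\psi-U^h+U)|_2^2+|\psi|_2^2+|\dot\psi|_2^2+|\partial_y\psi|_2^2+h^2+(h')^2+\mathbf 1_{\gamma_{\mathrm p}}h .
\]

\begin{lemma}\label{l:sections}
Let $(\varphi,U_\varphi)$ be $(\bar v,U)$ or $(\dot{\bar v},\dot U)$, and put $\tilde\varphi:=\varphi\circ\Theta^{-1}-\varphi$. On almost every section,
\begin{equation}\label{shift}
|\tilde\varphi|_2+|\partial_y\tilde\varphi|_2+|\nabla_z(\tilde\varphi-U_\varphi^h+U_\varphi)|_2\le C(|h|+|h'|).
\end{equation}
Moreover, $\|w\|\le C(\|\delta\|+\|h\|_{L^2(\gamma)})$ and
\begin{equation}\label{eX}
\|\delta\|^2+\|(1-\eta)\delta\|_\bV^2+\int_\gamma e\dd y\le C\cX .
\end{equation}
\end{lemma}

\begin{proof}
The map $\Theta^{-1}$ moves points by $O(|h|)$ in the $z_1$-direction. Its $z$-gradient differs from the identity by $O(|h|)$, and its $z_1$-component has $y$-derivative $O(|h'|)$. Both $\varphi$ and $\partial_y\varphi$ are bounded in $H^1$ on each section, which gives the first two bounds in \eqref{shift}.

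In the third, the $H^2$-part of $\varphi$ contributes $O(|h|)$. The function $U_\varphi\circ\Theta^{-1}-U_\varphi^h$ vanishes for $|z|\le\ell/4$, and its gradient is $O(|h||z|^{-3/2})$ elsewhere. This proves \eqref{shift}. The other claims follow from \eqref{shift}, \eqref{Uh}, and the identity $\delta=w\circ\Theta^{-1}+(\bar v\circ\Theta^{-1}-\bar v)$.
\end{proof}

Let $\hat\psi(\xi,z_2)$ be the unitary Fourier transform in $z_1$. For $\xi>0$ set
\[
\psi^\sharp(\xi):=\xi^{3/2}\hat\psi(\xi,\cdot/\xi)\in\mathfrak h:=L^2(\R;\mathbb C^3).
\]
We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the product and norm of $\mathfrak h$. For real functions, Plancherel's theorem reads
\begin{equation}\label{plancherel}
(\psi_1,\psi_2)_2=2\re\int_0^\infty\langle\psi_1^\sharp,\psi_2^\sharp\rangle\,\xi^{-4}\dd\xi .
\end{equation}
Under this transform $\partial_1$ becomes multiplication by $i\xi$, and $\partial_2$ becomes $\xi$ times the derivative in $\mathfrak h$.

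By homogeneity, $\sU:=U^\sharp(\xi)$ does not depend on $\xi$, and $(U^h-U)^\sharp=(e^{-ih\xi}-1)\sU$. By \eqref{plancherel}, $|\nabla_z(U^1-U)|_2$ is a fixed multiple of the norm of $\sU$ in $H^1(\R\setminus\{0\})$. So $\sU$ belongs to this space and depends smoothly on $(t,y)$. Its jump at $0$ is a fixed nonzero multiple of $\bq(t,y,0)$. In particular $|\sU|\ge c$ on $[t_0,t_1]\times\supp\vartheta$. With
\[
\mathsf d(\xi):=|\psi^\sharp(\xi)-(e^{-ih\xi}-1)\sU|,
\]
the definition of $e$ gives
\begin{equation}\label{fourier-e}
\int_0^\infty\Big(\mathsf d^2\,\xi^{-2}+\big(|\psi^\sharp|^2+|\dot\psi^\sharp|^2\big)\xi^{-4}\Big)\dd\xi\le e .
\end{equation}
The lower order terms will be measured by
\[
n(t,y):=\int_0^\infty|\psi^\sharp|^2\xi^{-3}\dd\xi,\qquad\cZ(t):=\|\delta\|^2+\int_\gamma\big(n+h^2\big|\log|h|\big|\big)\dd y .
\]

\begin{lemma}[Lower order terms]\label{l:lower}
For every $\eps>0$ there is $C_\eps$ such that, if $t_1$ is close enough to $t_0$,
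\[
\cZ\le\eps\cX+C_\eps L^2\|\delta\|^2+C\exp(-L)\qquad\text{on }[t_0,t_1],\text{ for all }L\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\eps<1$ and write $l:=|\log|h||$, with $h^2l:=0$ where $h=0$. Split the integral defining $n$ at $\xi=1/\eps$. Since $\int_1^\infty\min\{h^2\xi^2,1\}\xi^{-3}\dd\xi\le Ch^2l$, we obtain from \eqref{fourier-e}
\[
n\le\eps^{-1}|\psi|_2^2+C\eps e+Ch^2l .
\]
It remains to bound $h^2l$. By \eqref{hsmall} we may assume $|h|l\le\eps$. On $\gamma_{\mathrm p}$ this gives $h^2l\le\eps e$. Where $l>L$, it gives $h^2l\le|h|\le\exp(-L)$.

At the remaining points $|\sU|\ge c$ and $l\le L$. Put $\xi_0:=l/\eps\le1/|h|$. On $[\xi_0,2\xi_0]$ we have $c|h|\xi\le|\psi^\sharp|+\mathsf d$. Squaring and integrating against $\xi^{-3}$ yields $h^2\le C\xi_0|\psi|_2^2+Ce/\xi_0$. Therefore $h^2l\le C\eps^{-1}L^2|\psi|_2^2+C\eps e$. We integrate over $\gamma$, use \eqref{eX}, and rename $\eps$.
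\end{proof}

\subsection{The corrector and the relative energy inequality}\label{ss:corr}

We would like to test \eqref{mom-X} with $\dot{\bar v}\circ\Theta^{-1}$, but this function has no time derivative. We replace it by a function $\dot{\bar v}+\phi$ with $\phi$ linear in $\delta$.

For $y$ near $\supp\vartheta$ define
\[
\alpha:=\frac{\dot\bq\otimes\bq}{|\bq|^2},\qquad\alpha_0:=\alpha|_{z_1=0},\qquad U_\circ:=\dot U-\alpha_0U .
\]
By (R3), $\alpha\JUMP{\bar v}=\JUMP{\dot{\bar v}}$ and $\JUMP{U_\circ}=0$. Hence $\sU_\circ:=U_\circ^\sharp$ belongs to $H^1(\R)$. Define an operator $\cT=\cT(t,y)$ on real functions in $L^2(\R^2;\R^3)$ by
\[
(\cT\psi)^\sharp(\xi):=\frac{\langle\psi^\sharp(\xi),\sU\rangle}{|\sU|^2}\,\sU_\circ .
\]
The corrector and its leading part are
\begin{equation}\label{phi}
\phi:=\vartheta\,(\alpha\psi+\eta\,\cT\psi),\qquad\cM\psi:=\vartheta\,(\alpha_0\psi+\cT\psi).
\end{equation}
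The operator $\cM$ acts on $\psi^\sharp(\xi)$ by a bounded operator of $\mathfrak h$ which is independent of $\xi$ and smooth in $(t,y)$.

\begin{lemma}[Properties of the corrector]\label{l:corr}
The function $\zeta:=\dot{\bar v}+\phi$ is admissible in \eqref{mom-X} on $[t_0,t_1]$. We have $\|\phi\|\le C\|\delta\|$ and $\|\dot\phi\|^2\le C\cX$. On almost every section,
\begin{equation}\label{weighted}
|\partial_y\phi|_2^2+|\nabla_z(\phi-\cM\psi)|_2^2+|\langle z\rangle\nabla_z\psi|_2^2+|\langle z\rangle\nabla_z\cM\psi|_2^2\le Ce .
\end{equation}
Finally, $w_1:=\zeta\circ\Theta-\dot{\bar v}$ belongs to $\bV(K_0)$, and $\|w_1\|_\bV^2\le C\cX$.
\end{lemma}

\begin{proof}
By \eqref{plancherel}, $\cT$ and its derivatives in $(t,y)$ are bounded on $L^2(\R^2)$. This gives the bounds on $\phi$, $\dot\phi$ and $\partial_y\phi$. Since $\cT$ sends $\sU$ to $\sU_\circ\in H^1(\R)$, the function $\cT\psi$ lies in $H^1(\R^2)$, and
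\[
|\nabla_z(\cT\psi-U_\circ^h+U_\circ)|_2^2\le C\int_0^\infty\mathsf d^2\xi^{-2}\dd\xi\le Ce .
\]
Together with \eqref{Uh}, this bounds $\langle z\rangle\nabla_z\cT\psi$, and the definition of $e$ likewise bounds $\langle z\rangle\nabla_z\psi$. Now \eqref{weighted} follows from
\begin{equation}\label{phi-M}
\phi-\cM\psi=\vartheta\big((\alpha-\alpha_0)\psi+(\eta-1)\cT\psi\big),
\end{equation}
in which both coefficients are $O(\langle z\rangle)$. As $\alpha_0U+U_\circ=\dot U$, we also obtain
\begin{equation}\label{phi-sing}
|\nabla_z(\phi-\vartheta\dot U^h+\vartheta\dot U)|_2^2\le Ce .
\end{equation}

Since $\cT\psi$ has no jump,
\[
\JUMP\zeta=(1-\vartheta\eta)\JUMP{\dot{\bar v}}+\vartheta\eta\,\alpha\JUMP v .
\]
The second term vanishes off $K_h$. The first vanishes off $K_0$. It also vanishes on $K_0\setminus K_h$, because $h<0$ there and thus $\vartheta=\eta=1$. So $\zeta\in\bV(K_h)$ and $w_1\in\bV(K_0)$.

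Finally, $w_1\circ\Theta^{-1}=\phi-(\dot{\bar v}\circ\Theta^{-1}-\dot{\bar v})$. We compare \eqref{phi-sing} with \eqref{shift}. The only term left over is $(1-\vartheta)\nabla_z(\dot U^h-\dot U)$, whose squared norm is at most $C\mathbf 1_{\gamma_{\mathrm p}}h\le Ce$ by \eqref{Uh}.
\end{proof}

Put $\bar p:=m\dot{\bar v}+B\bar v$ and $p_\delta:=m\dot\delta+B\delta$. Define
\begin{align*}
\cR(\varphi)&:=A(\bar v,\varphi)-(g,\varphi)\qquad\text{for }\varphi\in\bV,\\
\cJ(t,h)&:=a|X_tK_h|+bP(X_tK_h)-\int_{X_tK_h}\mu(t,x)\dd x .
\end{align*}
By Lemma \ref{l:regular}, the functional $\cR$ and its time derivative $\dot\cR$ vanish on $\bV(K_0)$. We introduce two static quantities and an inertial one:
\begin{align*}
E_0&:=\tfrac12A(\delta,\delta)+\cR(\delta)+\cJ(t,h)-\cJ(t,0),\\
E_1&:=\tfrac12\dot A(\delta,\delta)+\dot\cR(\delta)+A(\delta,\phi)+\cR(\phi)+\partial_t\cJ(t,h)-\partial_t\cJ(t,0),\\
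\cN&:=(\dot\delta,\dot B\delta)+(\dot\delta,B\phi)+(B\delta,\dot\phi).
\end{align*}
Here $\partial_t\cJ$ is taken at frozen $h$.

\begin{lemma}[Relative energy inequality]\label{l:rel}
For a.a.\ $t\in(t_0,t_1)$,
\begin{equation}\label{rel}
\Big(\tfrac12(m\dot\delta,\dot\delta)+E_0-(p_\delta,\phi)+c\int_{\gamma_{\mathrm p}}h\dd y+(1-\lambda)D\Big)(t)\le\int_{t_0}^t(E_1-\cN+C\cX)\dd s .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:graph}, $\cG(K)-\cJ(t,h)-\int_K\mu$ is constant in time. By the same lemma and $\mu\overline W=0$, we have $\Psi(K;\overline W)\le\partial_t\cJ(t,h)+\int_K\partial_t\mu$. We insert this in \eqref{en-X}, use \eqref{pinned}, and subtract \eqref{en-id} for $\bar v$. This gives
\begin{equation}\label{rel1}
\begin{aligned}
&\big[\sE(v)-\sE(\bar v)+\cJ(\cdot,h)-\cJ(\cdot,0)\big]_{t_0}^t+c\int_{\gamma_{\mathrm p}}h(t)\dd y+(1-\lambda)D(t)\\
&\qquad\le\int_{t_0}^t\big(\sS(v)-\sS(\bar v)+(F,\dot\delta)+\partial_t\cJ(\cdot,h)-\partial_t\cJ(\cdot,0)+CD\big)\dd s .
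\end{aligned}
\end{equation}
Recall that $g=F-\dot{\bar p}+B^*\dot{\bar v}$. Hence \eqref{mom-X} with $\zeta=\dot{\bar v}+\phi$ can be written as
\begin{equation}\label{rel2}
\ddt(p_\delta,\zeta)=(p_\delta,\dot\zeta)+(\dot\delta,B\zeta)-A(\delta,\zeta)-\cR(\phi),
\end{equation}
where we used $\cR(\dot{\bar v})=0$. Expanding in $\delta$, with $\dot{\bar p}=\dot m\dot{\bar v}+m\ddot{\bar v}+\dot B\bar v+B\dot{\bar v}$, we find
\begin{gather*}
\sE(v)-\sE(\bar v)-(p_\delta,\dot{\bar v})=\sE(\delta)+\cR(\delta)+(F-\dot{\bar p},\delta),\\
\sS(v)-\sS(\bar v)+(F,\dot\delta)-(p_\delta,\ddot{\bar v})-(\dot\delta,B\dot{\bar v})+A(\delta,\dot{\bar v})=\sS(\delta)+\dot\cR(\delta)+\ddt(F-\dot{\bar p},\delta).
\end{gather*}
We subtract the integral of \eqref{rel2} from \eqref{rel1} and insert these identities. The terms with $F-\dot{\bar p}$ cancel, and all terms at $t_0$ vanish. We arrive at \eqref{rel} after bounding $(\dot m\dot\delta,\dot\delta)$, $(m\dot\delta,\dot\phi)$ and $D$ by $C\cX$.
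\end{proof}

\subsection{The static terms}\label{ss:static}

\begin{lemma}\label{l:static}
If $\ell$ is small enough, and then $t_1$ is close enough to $t_0$,
\[
E_0\ge c\big(\|w\|_\bV^2+\|h\|_{H^1(\gamma)}^2\big)-C\cZ,\qquad|E_1|\le C(\cX+\cZ).
\]
\end{lemma}

\begin{proof}
{\bf Surface terms:} The difference $\cJ(t,h)-\cJ(t,0)$ is the integral over $\gamma$ of a smooth function of $(t,y,h,h')$. Near $(h,h')=0$ this function is uniformly convex in $h'$, because $b>0$. The first variation at $h=0$ is $\int_\gamma\widehat Gh\dd y$, since $a+b\kappa-\mu=G$ on the front. Taylor's formula gives, with constants independent of $\ell$,
\begin{equation}\label{surf}
\begin{aligned}
\cJ(t,h)-\cJ(t,0)&\ge\int_\gamma\widehat Gh\dd y+c\|h'\|_{L^2}^2-C\|h\|_{L^2}^2,\\
\partial_t\cJ(t,h)-\partial_t\cJ(t,0)&=\int_\gamma\partial_t\widehat G\,h\dd y+O(\|h\|_{H^1}^2).
\end{aligned}
\end{equation}

{\bf Expansion of the bulk terms:} Put
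\[
\cF_0(v):=\tfrac12A(v,v)-(g,v),\qquad\cF_1(v,\zeta):=\tfrac12\dot A(v,v)-(\dot g,v)+A(v,\zeta)-(g,\zeta).
\]
The bulk parts of $E_0$ and $E_1$ are $\cF_0(v)-\cF_0(\bar v)$ and $\cF_1(v,\zeta)-\cF_1(\bar v,\dot{\bar v})$. We insert $v=(\bar v+w)\circ\Theta^{-1}$ and $\zeta=(\dot{\bar v}+w_1)\circ\Theta^{-1}$. With $\mathsf y:=|Y|+|\nabla Y|$, a change of variables gives
\begin{equation}\label{expA}
A(\varphi_1\circ\Theta^{-1},\varphi_2\circ\Theta^{-1})=A(\varphi_1,\varphi_2)+A'_Y(\varphi_1,\varphi_2)+O\Big(\int_\Omega\mathsf y^2|\nabla\varphi_1||\nabla\varphi_2|\dd x\Big).
\end{equation}
The coefficients of $A'_Y$ are $O(\mathsf y)$, and these constants do not depend on $\ell$. The same holds for $\dot A$.

For $\tilde g\in\{g,\dot g\}$, $\varphi\in\{\bar v,\dot{\bar v}\}$ and $\tilde w\in\bV$ we claim that
\begin{equation}\label{expg}
\big(\tilde g,(\varphi+\tilde w)\circ\Theta^{-1}\big)=(\tilde g,\varphi+\tilde w-\partial_Y\varphi)+O\big(\|h\|_{L^2}\|\tilde w\|_\bV+\cZ\big).
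\end{equation}
Indeed, on each section $\tilde g$ is bounded in $L^2(Q)$, and $\tilde w\circ\Theta^{-1}-\tilde w$ has norm at most $C|h|\|\partial_1\tilde w\|_{L^2(Q)}$. For $\varphi$ we apply Taylor's formula to $s\mapsto\varphi\circ(\mathrm{id}+sY)^{-1}$ on $[0,1]$. By (R2), its second derivative is bounded by $Ch^2$ times the sum of $|z-(sh,0)|^{-3/2}$ and a function bounded in $L^2(Q)$. We conclude by Lemma \ref{l:regular}, Item 1, because $|z|^{-3/2}\in L^{6/5}(Q)$ and
\[
\int_Q|z|^{-1/2}|z-(sh,0)|^{-3/2}\dd z\le C\big|\log|sh|\big| .
\]

{\bf Estimate of $E_0$:} By \eqref{expA} and \eqref{expg}, the terms of first order in $(w,Y)$ are
\[
\cR(w)+\tfrac12A'_Y(\bar v,\bar v)+(g,\partial_Y\bar v)=-\int_\gamma\widehat Gh\dd y,
\]
where we used $w\in\bV(K_0)$ and \eqref{G-stat}. They cancel the first term in \eqref{surf}. With $c_0,C_0$ independent of $\ell$, \eqref{Acoerc} gives
\begin{align*}
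E_0\ge{}&c_0\big(\|w\|_\bV^2+\|h'\|_{L^2}^2\big)-C_0\int_\Omega\big(\mathsf y^2|\nabla\bar v|^2+\mathsf y|\nabla\bar v||\nabla w|+\mathsf y|\nabla w|^2\big)\dd x\\
&-C\big(\|w\|^2+\|h\|_{L^2}\|w\|_\bV+\cZ\big).
\end{align*}
We have $\mathsf y\le C_0(|h'|+|h|/\ell)\mathbf 1_{|z|<\ell}$, and $\int_{|z|<\ell}|\nabla\bar v|^2\dd z\le C_0\ell$ on every section. Thus, after enlarging $C_0$,
\[
\int_\Omega\mathsf y^2|\nabla\bar v|^2\dd x\le C_0\ell\|h'\|_{L^2}^2+C\|h\|_{L^2}^2 .
\]
We apply Young's inequality and fix $\ell$ so small that the terms with $h'$ are absorbed. Then we make $\|\mathsf y\|_\infty$ small by \eqref{hsmall}. Since $\|w\|^2+\|h\|^2_{L^2}\le C\cZ$ by Lemma \ref{l:sections}, the first estimate follows.

{\bf Estimate of $E_1$:} The terms of first order in $(w,w_1,Y)$ are
\[
\dot\cR(w)+\cR(w_1)+\tfrac12\dot A'_Y(\bar v,\bar v)+A'_Y(\bar v,\dot{\bar v})+(\dot g,\partial_Y\bar v)+(g,\partial_Y\dot{\bar v}).
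\]
The first two vanish. The others form the time derivative of the left-hand side of \eqref{G-stat} at frozen $Y$. So they equal $-\int_\gamma\partial_t\widehat G\,h\dd y$, and they cancel with \eqref{surf}. Both $\nabla\bar v$ and $\nabla\dot{\bar v}$ are bounded in $L^2$ on every section. Hence the remaining terms are at most $C(\|w\|_\bV^2+\|w_1\|_\bV^2+\|h\|_{H^1}^2+\cZ)$, and Lemma \ref{l:corr} applies.
\end{proof}

\subsection{The inertial terms}\label{ss:inertial}

On a section, the Cauchy--Schwarz inequality bounds $\cN$ only by $e^{1/2}|h|^{1/2}+e$, which is not enough. The next lemma removes this loss. It rests on the fact that a translation by $h$ turns the phase at frequency $2\xi$ exactly twice as far as the phase at frequency $\xi$.

\begin{lemma}[Cancellation between frequencies]\label{l:null}
Let $M(t,y)$ be complex-linear operators on $\mathfrak h$, of class $\mathrm C^1$ in $t$, with $M$ and $\dot M$ uniformly bounded. For $t\in(t_0,t_1)$ and a.a.\ $y\in\gamma\setminus\gamma_{\mathrm p}$,
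\[
\Big|\int_{t_0}^t\!\int_0^\infty\re\langle\dot\psi^\sharp,M\psi^\sharp\rangle\,\xi^{-3}\dd\xi\dd s\Big|\le Cn(t,y)+C\int_{t_0}^t(e+n)\dd s .
\]
\end{lemma}

\begin{proof}
For a.a.\ $y$ and $\xi$, the map $s\mapsto\psi^\sharp(s,y,\xi)$ is absolutely continuous and vanishes at $t_0$. The integrals below converge absolutely, because $\int|\dot\psi^\sharp||\psi^\sharp|\xi^{-3}\dd\xi\le|\dot\psi|_2|\partial_1\psi|_2$ and $n\le|\psi|_2|\partial_1\psi|_2$.

Call a function of $(s,\xi)$ \emph{harmless} if it has the form $\partial_sN+R$, where
\[
|N|\le C|\psi^\sharp|^2,\qquad|R|\le C\,\mathsf d\,\big(|\dot\psi^\sharp|+|\psi^\sharp|\big)+C|\psi^\sharp|^2 .
\]
In these bounds we allow each factor to be replaced by the sum of its values at $\xi$ and $2\xi$. By \eqref{fourier-e} and the Cauchy--Schwarz inequality, the integral of a harmless function against $\xi^{-3}\dd\xi\dd s$ obeys the asserted bound. A harmless function remains so when multiplied by a $\mathrm C^1$ function of $s$.

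{\bf Reduction to one complex coordinate:} Write $\psi^\sharp=\sfc\,\sU+\psi^\perp$, with $\sfc\in\mathbb C$ and $\psi^\perp\perp\sU$. Then
\[
|\psi^\perp|\le\min\{\mathsf d,|\psi^\sharp|\},\qquad|\sfc-(e^{-ih\xi}-1)|\le C\mathsf d,\qquad|\dot\sfc|\le C(|\dot\psi^\sharp|+|\psi^\sharp|).
\]
We have
\[
\langle\dot\psi^\sharp,M\psi^\sharp\rangle=\langle\dot\psi^\sharp,M\psi^\perp\rangle+\partial_s\langle\psi^\perp,\sfc M\sU\rangle-\langle\psi^\perp,\partial_s(\sfc M\sU)\rangle+|\sfc|^2\langle\dot\sU,M\sU\rangle+\dot\sfc\,\bar\sfc\,\langle\sU,M\sU\rangle .
\]
The first four terms are harmless, and so is $\re(\dot\sfc\,\bar\sfc)=\frac12\partial_s|\sfc|^2$. The factor $\langle\sU,M\sU\rangle$ does not depend on $\xi$. It therefore remains to treat $\omega(\xi):=\im(\dot\sfc\,\bar\sfc)(\xi)$, multiplied by a $\mathrm C^1$ function of $s$.

{\bf Doubling the frequency:} By a change of variables,
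\begin{equation}\label{double}
\int_0^\infty\omega(\xi)\,\xi^{-3}\dd\xi=\frac12\int_0^\infty\big(\omega(2\xi)-2\omega(\xi)\big)\,\xi^{-3}\dd\xi .
\end{equation}
Let $\vec\sfc=(\sfc_1,\sfc_2):=(\sfc(\xi),\sfc(2\xi))\in\mathbb C^2$. Then $\omega(2\xi)-2\omega(\xi)$ is the value on $\partial_s\vec\sfc$ of the real one-form
\[
\varpi:=\im(\bar\sfc_2\,\mathrm d\sfc_2)-2\im(\bar\sfc_1\,\mathrm d\sfc_1).
\]
The point $\vec\sfc$ lies within $C(\mathsf d(\xi)+\mathsf d(2\xi))$ of the embedded closed curve
\[
\mathcal C(\theta):=(e^{i\theta}-1,\,e^{2i\theta}-1),\qquad\theta\in\R/2\pi\mathbb Z .
\]
Along this curve $\varpi=2(\cos\theta-\cos2\theta)\,\mathrm d\theta$. This form has the \emph{periodic} primitive $2\sin\theta-\sin2\theta$.

For $\vec\sfc$ in a tubular neighborhood of the curve, with nearest point $\mathcal C(\theta)$, define
\[
N(\vec\sfc):=2\sin\theta-\sin2\theta+\varpi_{\mathcal C(\theta)}\big(\vec\sfc-\mathcal C(\theta)\big).
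\]
After a cutoff, $N\in \mathrm C_c^\infty(\mathbb C^2)$, and $\mathrm dN=\varpi$ as covectors of $\mathbb C^2$ at every point of the curve. Both forms have globally Lipschitz coefficients, so $|\varpi-\mathrm dN|\le C\dist(\cdot,\mathcal C)$ on $\mathbb C^2$. Moreover, $N$ and $\mathrm dN$ vanish at $\mathcal C(0)=0$, so $|N(\vec\sfc)|\le C|\vec\sfc|^2$. Consequently
\[
\omega(2\xi)-2\omega(\xi)=\partial_sN(\vec\sfc)+O\big((\mathsf d(\xi)+\mathsf d(2\xi))\,|\partial_s\vec\sfc|\big)
\]
is harmless. In view of \eqref{double}, this proves the lemma.
\end{proof}

\begin{lemma}\label{l:inertial}
For a.a.\ $t\in(t_0,t_1)$,
\[
|(p_\delta,\phi)|\le C\cX^{1/2}\|\delta\|+C\cZ,\qquad\Big|\int_{t_0}^t\cN\dd s\Big|\le C\cZ(t)+C\int_{t_0}^t(\cX+\cZ)\dd s .
\]
\end{lemma}

\begin{proof}
On $\gamma\times Q$ we have $B=(\beta_0(t,y)+O(|z|))\partial_1+O(1)\partial_y$, with $\beta_0$ smooth. The same holds for $\dot B$ with $\dot\beta_0$. The volume element is $(1+O(|z|))\dd y\dd z$.

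By \eqref{eX} and \eqref{weighted}, the following are $O(\cX^{1/2})$ in $L^2$: the gradient of $(1-\eta)\delta$, the $y$-derivatives of $\psi$ and $\phi$, the function $\nabla_z(\phi-\cM\psi)$, and the $z$-gradients of $\psi$ and $\cM\psi$ multiplied by $\langle z\rangle$. The differences $\delta-\psi$ and $\phi-\cM\psi$, and their time derivatives, carry a factor $\langle z\rangle$, cf.\ \eqref{phi-M}. We may therefore freeze all coefficients at $z=0$, and we obtain
\begin{align*}
(B\delta,\phi)&=\int_\gamma\beta_0(\partial_1\psi,\cM\psi)_2\dd y+O(\cX^{1/2}\|\delta\|),\\
\cN&=\int_\gamma\Big(\dot\beta_0(\dot\psi,\partial_1\psi)_2+\beta_0(\dot\psi,\partial_1\cM\psi)_2+\beta_0(\partial_1\psi,\cM\dot\psi+\dot\cM\psi)_2\Big)\dd y+O(\cX).
\end{align*}
By \eqref{plancherel}, the products without $\dot\psi$ are bounded by $Cn$. Since $|(m\dot\delta,\phi)|\le C\cX^{1/2}\|\delta\|$, the first estimate follows.

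On $\gamma\setminus\gamma_{\mathrm p}$, the three products containing $\dot\psi$ have the form treated in Lemma \ref{l:null}. On $\gamma_{\mathrm p}$ they are at most $C|\dot\psi|_2|\partial_1\psi|_2$, which is bounded by $Ce$ because of \eqref{Uh} and $h\le e$. We integrate over $\gamma$ and use \eqref{eX}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, Items 3 and 4}\label{ss:end}

{\bf Ad 3.:} Lemmata \ref{l:rel}, \ref{l:static} and \ref{l:inertial}, together with Young's inequality, give
\[
\cX(t)\le C_1\cZ(t)+C_1\int_{t_0}^t(\cX+\cZ)\dd s\qquad\text{for a.a.\ }t\in(t_0,t_1).
\]
We apply Lemma \ref{l:lower} with $\eps=1/(2C_1)$, shortening the interval for the last time. For $L\ge1$ put $\mathcal Y_L:=\cX+L^2\|\delta\|^2$. Since $\delta(t_0)=0$,
\[
L^2\|\delta(t)\|^2\le2L^2\int_{t_0}^t\|\delta\|\,\|\dot\delta\|\dd s\le L\int_{t_0}^t\mathcal Y_L\dd s .
\]
Hence $\mathcal Y_L(t)\le C_2\exp(-L)+C_2L\int_{t_0}^t\mathcal Y_L\dd s$, where neither $C_2$ nor $t_1$ depends on $L$. By Gronwall's lemma,
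\[
\cX(t)\le C_2\exp\big(-L+C_2L(t-t_0)\big)\qquad\text{for a.a.\ }t\in(t_0,t_1).
\]
Letting $L\to\infty$, we find $\cX=0$ a.e.\ in $(t_0,t_2)$, with $t_2:=\min\{t_1,t_0+1/C_2\}$. Thus $u=\bar u$ and $K=\bar K$ at almost all times in $(t_0,t_2)$. This extends to all times in that interval, because $u$, $\bar u$ and $\bar K$ are continuous and $K$ is monotone. It contradicts the definition of $t_0$. So $t_0=T_*$, and the pairs agree on $[0,T_*]$.

\noindent{\bf Ad 4.:} By Theorem \ref{thm:limit} and Item 3, every sequence $k\to\infty$ has a subsequence whose limit equals $(\bar u,\bar K)$ on $[0,T_*]$. There $D=0$, so \eqref{defect} gives $\cQ(u_k-\bar u)(t)\to0$ and $D_k(t)\to0$ for all $t\in[0,T_*]$. The claim follows from Korn's inequality and \eqref{semistab}. \hfill$\square$

\end{document}
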